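\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{theorem}{Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\large\bf Twisted Quantum $\cW$ Algebras and\\
Instantons of Non-Simply-Laced Groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

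\begin{abstract}
We construct sectors of the quantum $\cW$ algebras of type $D$ and $E$ that
are twisted by the centre of the group. We prove that the norms of their
Whittaker vectors are the five-dimensional instanton partition functions
of the gauge groups $B_\ell$, $C_\ell$, $F_4$ and $G_2$.
\end{abstract}

\section{Introduction}

The instanton partition function of a pure gauge theory in four dimensions
is the norm of a Whittaker vector of a $\cW$ algebra. For simply-laced
groups this form of the AGT relation \cite{AGT} is proved in \cite{BFN}.
For the other groups, the proposal of \cite{KMST} uses sectors twisted by
a diagram automorphism. In five dimensions the partition function is the
character of the ring of functions on the instanton moduli space, and the
$\cW$ algebra is replaced by its quantum deformation
\cite{SKAO,AKOS,FF,FR}. Unitary groups are treated in \cite{AY,Ya,Ta,Ne2}.

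The question of a five-dimensional relation for general groups was raised
in \cite{KS}. For non-simply-laced groups we know of no earlier statement,
even a conjectural one. The difficulty already appears classically: Brini
and Osuga ruled out candidate Seiberg--Witten curves for these groups that
had been suggested by integrable systems \cite{BO}.

In this article we show that the twist must be made by a \emph{central
element} of a simply-laced group $G'$, according to the rule
\[
 B_\ell\leftarrow D_{2\ell},\qquad C_\ell\leftarrow D_{\ell+2},\qquad
 F_4\leftarrow E_7,\qquad G_2\leftarrow E_6 .
\]
We construct the twisted modules, compute their Kac determinants, and
prove the five-dimensional AGT relation for every non-simply-laced simple
group and every instanton number.

Several ingredients come from earlier work. The rule above is a folding of
affine Dynkin diagrams \cite{OT}. Twisted algebras of type $A$ appear in
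\cite{Sh,BG}, and their link with the $SL_2(\Z)$ symmetry of the toroidal
algebra, used in Appendix A, is the idea of \cite{BG}. Our generators are
the $qq$-characters of \cite{Nek,KP}; see also \cite{As}. Comparison of
residues goes back to Zamolodchikov's recursion \cite{Za}; for unitary
groups see \cite{Ya,SB}.

Section 2 introduces the generators and a partial Miura transformation.
The twisted modules are built in Section 3, and their Kac determinants and
Whittaker vectors are studied in Section 4. The main theorem is in Section
5, and Section 6 contains a discussion. The appendices supply the singular
vectors for long roots and the geometric residue formula.

\section{Quantum $\cW$ algebras of simply-laced type}

We fix algebraically independent complex numbers $q_1=q$ and $q_2=t^{-1}$,
together with their rational powers, and put $p=q_1q_2$ and $v=p^{1/2}$.

\subsection{Generators}

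Let $G'$ be simply connected and simply laced, with maximal torus $\TT'$,
nodes $i\in I$, simple roots $\alpha'_i$ and fundamental weights
$\omega'_i$. Put $C_{ij}(v)=(v+v^{-1})\delta_{ij}-\delta_{i\sim j}$.
The bosons $y_{i,n}$ and $a_{i,n}=\sum_jC_{ij}(v^n)y_{j,n}$ $(n\neq0)$
act on a Fock space $F$ with
\[
 [a_{i,n},y_{j,m}]=-\tfrac1n(1-q_1^n)(1-q_2^n)v^{-n}\,
 \delta_{ij}\delta_{n+m,0}.
\]
For $x\in\TT'$ and a coweight $\eta$, called the \emph{winding}, set
\begin{align*}
 Y_i(z)&=x^{\omega'_i}z^{(\eta,\omega'_i)}
 :\exp\Big(\sum_{n\neq0}y_{i,n}z^{-n}\Big):\,,\\
 A_i(z)&=\;:Y_i(vz)Y_i(z/v)\prod_{j\sim i}Y_j(z)^{-1}:\,.
\end{align*}

Let $\fM(V,U)$ be the Nakajima variety \cite{Na} with framing $U$, where
stability means that $U$ generates $V$. Let $\C^*$ scale all arrows, so
that linear coordinates have character $v$. The cotangent class is
\[
 \Omega=v\sum_i(U_i^*V_i+V_i^*U_i)-v\sum_{i,j}C_{ij}(v)V_i^*V_j .
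\]
Write $\lambda(E)=\sum_j(-1)^j\Lambda^jE$ and
$\Theta=q_1^{\dim\fM/2}\lambda(q_1^{-1}\Omega)$. If $z_{i,b}$ are the
characters of $U_i$ and $s_{i,a}$ the Chern roots of $V_i$, define
\begin{equation}\label{qq}
 \mathcal T_U=\sum_{\dim V}\chi\Big(\fM(V,U),\ \Theta\otimes
 :\prod_{i,b}Y_i(z_{i,b})\prod_{i,a}A_i(s_{i,a})^{-1}:\Big).
\end{equation}
The matrix elements of the vertex operator are symmetric Laurent
polynomials in the $s_{i,a}$, so they are classes in equivariant
$K$-theory. The sum is finite. The \emph{generator} $T_i(z)=Y_i(z)+\cdots$
is $\mathcal T_U$ for a one-dimensional $U=U_i$. In type $A$ the nonempty
varieties are then points, and the $T_i$ are the generators $W^i$ of
\cite{AKOS}, up to rescaling of arguments.

Localization with respect to the torus of $U$ gives
\begin{equation}\label{prod}
 \mathcal T_U=\prod_{b<c}f_{i_bi_c}(z_c/z_b)\cdot
 T_{i_1}(z_1)\cdots T_{i_w}(z_w),
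\end{equation}
where $f_{ij}^{-1}$ is the contraction of $Y_i$ with $Y_j$. Indeed, for two
factors $(V,U)$ and $(\widetilde V,\widetilde U)$ of the fixed locus, the
conormal class is $v(N+N^*)$ with
$N=U^*\widetilde V+V^*\widetilde U-\sum C_{ij}(v)V_i^*\widetilde V_j$.
A Chern root $s$ of $N$ contributes
\[
 \frac{(1-q_1s/v)(1-q_2s/v)}{(1-vs)(1-s/v)} ,
\]
which is also the contraction of $Y_i(z)$ with $A_i(sz)^{-1}$.

\subsection{Partial Miura transformation}

For $J\subset I$ we have $F=F^J\otimes F^\perp$, where $F^J$ is generated
by the $a_{i,-n}$ with $i\in J$, and $F^\perp$ by the $y_{l,-n}$ with
$l\notin J$. Accordingly $Y_i=Y_i^JY_i^\perp$. Let $T^J_i(z)$, $i\in J$,
be the generators for the subdiagram $J$, acting on $F^J$.

\begin{lemma}\label{miura}
Let $\eta$ lie in the span of the $\alpha'_i$, $i\in J$. Every mode of
$T_k(z)$ is a locally finite sum of operators $X\otimes X^\perp$. Here $X$
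is a locally finite combination of words in the modes of the $T_i^J$, and
$X^\perp$ is a coefficient of a normally ordered monomial in the
$Y_i^\perp$. The mode numbers add up to that of $T_k$, and the numerical
coefficients do not depend on $x$.
\end{lemma}

\begin{proof}
In \eqref{qq} fix $V'=\bigoplus_{l\notin J}V_l$. For $i\in J$ put
$U'_i=U_i\oplus\bigoplus_{l\notin J,\,l\sim i}V_l$. Composing arrows along
paths in $J$ gives a map from $\fM_J(V_J,U')$ to a vector space $\mathsf P$,
a sum of spaces $\operatorname{Hom}(U'_i,U'_j)$. If enough paths are taken,
this map is proper for all $V_J$: the affine quiver variety is a cone, and
these functions vanish together only at its vertex.

Let $\mathsf P_0$ be the space of arrows not meeting $J$. Let $\mathcal N$
be the quotient by $\prod_lGL(V_l)$ of the open part of
$\mathsf P\times\mathsf P_0$ on which $U$ generates $V'$. The corresponding
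quotient of $\fM_J(V_J,U')\times\mathsf P_0$ is proper over $\mathcal N$.
In it, $\fM(V,U)$ is the regular zero locus of the moment maps at the nodes
$l\notin J$. These maps, and the class $\Omega-\Omega_J$, are pulled back
from $\mathcal N$ and do not depend on $V_J$.

The direct image on $\mathsf P$ of a class $\phi$ is
$\lambda(\mathsf P^*)\chi(\fM_J,\phi)$. Hence the sum over $V_J$ equals
\[
 \chi\big(\mathcal N,\ \phi_0\otimes\lambda(\mathsf P^*)\,
 \mathcal T^J_{U'}\otimes(\text{a monomial in the }Y_i^\perp)\big)
\]
for a localized class $\phi_0$ independent of $x$. The matrix elements of
$\lambda(\mathsf P^*)\mathcal T^J_{U'}$ are Laurent polynomials in the
Chern roots of $V'$; the fractional powers combine into
$(\det V_l)^{-(\eta,\alpha'_l)}$. Expand in monomials and apply
\eqref{prod} to $J$.
\end{proof}

Thus a map intertwining the $T^J_i$, tensored with the identity of
$F^\perp$, intertwines all the $T_k$. For $J=\{i\}$ this shows that the
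$T_k$ commute with the screening charges.

\section{Twisted sectors}

Fock modules with winding are twisted, but they are not graded. We obtain
highest weight modules from them by a limit. From now on $r=2$ or $3$, and
modes are numbered by
\[
 T_i(z)=\sum_nT_{i,n}z^{-n/r},\qquad n\equiv-r(\eta,\omega'_i)\pmod r .
\]

\subsection{The twisted modules of $q$-$\cW_2$ and $q$-$\cW_3$}

Take $G'=SL_r$, $\eta=(\frac1r,\dots,\frac1r,\frac1r-1)$ and
$x=x_0\varepsilon^{-r\eta}$. Here $\varepsilon$ is a variable, and $x_0$ is
a rational point whose first $r-1$ entries are distinct. The index
$n\notin r\Z$ determines $i$, so we write $w_n=T_{i,n}$. The quadratic
relations of \cite{AKOS} become
\begin{equation}\label{rel}
 \sum_{j\geq0}f_j\,(w_{m-rj}w_{n+rj}-w_{n-rj}w_{m+rj})=c_{m,n}w_{m+n}.
\end{equation}
On the right, $w_0=1$ and $w_n=0$ for the other multiples of $r$. The $f_j$
depend on $m,n$ modulo $r$, and $f_0=1$. The other $f_j$ and the $c_{m,n}$
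are divisible by $1-q_1$, and
$c_{m,-m}=\pm(1-q_1)(1-q_2)(v^m-v^{-m})/(1-p)$.

\begin{lemma}\label{pbw}
The vectors $w_{-n_1}\cdots w_{-n_j}|0\rangle$ with
$n_1\geq\dots\geq n_j>0$ are independent over $\C[\varepsilon]$. Their
$\C[\varepsilon]$-span $\mathcal L$ is stable under all $w_n$.
\end{lemma}

\begin{proof}
For $n>0$ we have $w_n|0\rangle\in\C\varepsilon^n|0\rangle$. If $m>n$,
then \eqref{rel} replaces $w_mw_n$ by shorter words and by words with a
larger right index. For words of a given length that do not kill
$|0\rangle$, the sums of indices taken from the right are bounded above.
So reordering terminates, and $\mathcal L$ is stable.

Independence can be checked at $q_1=q_2=\varepsilon=1$. There the $w_{-n}$
multiply by the coefficients of the positive powers of $z$ in the
elementary symmetric functions of $r$ series with product $1$. These
series have prescribed distinct leading terms and are otherwise arbitrary.
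By Hensel's lemma the coefficients take arbitrary values, so they are
algebraically independent.
\end{proof}

We put $M^{(r)}=\mathcal L/\varepsilon\mathcal L$. It is a graded highest
weight module, with one ordered generator in each degree $n\notin r\Z$.

\subsection{Twisted Fock modules}

Let $G$ be simple, simply connected and not simply laced, with lacing
number $r$, maximal torus $\TT$, roots $\Phi$ and Weyl group $W$. Note that
$-1\in W$. We attach to $G$ the following data, in Bourbaki's numbering.
\[
\begin{array}{c|c|c|c|c|c}
G&G'&J&k&k^*&\varpi\\ \hline
B_\ell\ (\ell\geq3)&D_{2\ell}&1,3,\dots,2\ell-1&2\ell-3&2\ell-3&
 \omega_{\ell-2}+\omega_{\ell-1}\\
C_\ell\ (\ell\geq2\text{ even})&D_{\ell+2}&\ell+1,\ell+2&\ell+1&\ell+1&\omega_\ell\\
C_\ell\ (\ell\geq3\text{ odd})&D_{\ell+2}&\ell+1,\ell+2&\ell+1&\ell+2&\omega_\ell\\
F_4&E_7&2,5,7&5&5&\omega_1+\omega_2\\
G_2&E_6&1,3,5,6&3&5&\frac43\omega_2
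\end{array}
\]
Each component of $J$ has type $A_{r-1}$. Put
$\eta=\frac12\sum_{i\in J}\alpha'_i$ if $r=2$, and
$\eta=\frac13(\alpha'_1+2\alpha'_3+\alpha'_5+2\alpha'_6)$ if $r=3$. This is
a coweight, and $e^{2\pi i\eta}$ is a central element of $G'$ of order $r$.

A node $l\notin J$ either has no neighbour in $J$, or is the middle of a
component $A_{2r-1}$ of $J\cup\{l\}$. Denote by a bar the orthogonal
projection along the roots of $J$. Put $\alpha_l^\vee=\bar\alpha'_l$, and
put $\alpha_l=\bar\alpha'_l$ in the first case and
$\alpha_l=r\bar\alpha'_l$ in the second. The pairings show that these are
the simple coroots and the short and long simple roots of $G$. The
fundamental weights of $G$ are the $\omega'_l$ with $l\notin J$. So the
subtorus $\widetilde\TT\subset\TT'$ orthogonal to $J$ is a finite cover of
$\TT$. In the table, $\bar\omega'_k=\bar\omega'_{k^*}=\varpi/2$.

Now take $x=u\,x_0\varepsilon^{-r\eta}$ with $u\in\widetilde\TT$, where
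$x_0$ is as above on each component of $J$. By Lemmas \ref{miura} and
\ref{pbw}, all $T_{i,n}$ preserve
$\mathcal L\otimes\dots\otimes\mathcal L\otimes F^\perp$. Reduction modulo
$\varepsilon$ gives the \emph{twisted Fock module}
\[
 \cF_u=M^{(r)}\otimes\dots\otimes M^{(r)}\otimes F^\perp .
\]
It is graded, with $y_{l,-n}$ of degree $rn$, and $T_{i,n}$ lowers the
degree by $n$. Let $P(d)$ be the dimension in degree $d$. Lemma \ref{miura}
remains valid on $\cF_u$ for every subdiagram containing $J$. By \eqref{qq},
\begin{equation}\label{lead}
 T_i(z)=u^{\bar\omega'_i}\big(T_i^\infty(z)+\cdots\big),\qquad
 T_i^\infty=\begin{cases}T_i^JY_i^\perp&(i\in J),\\ Y_i&(i\notin J).\end{cases}
\end{equation}
Here the zero modes of $F^\perp$ are omitted from $T_i^\infty$, and the
dots are a polynomial in the $u^{-\bar\alpha'_l}$ without constant term.

The centre of $SL_r$ acts on the $w_n$ through the grading of $M^{(r)}$.
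This has two consequences. First, $\cF_u$ depends up to isomorphism only on
the image of $u$ in $\TT$, so vacuum matrix elements are Laurent
polynomials on $\TT$. Second, a central element $c\in G'$ translates $u$ by
a central element of $G$, and this translation amounts to multiplying $T_i$
by $c^{\omega'_i}$. For $C_\ell$ the translation $u\mapsto-u$ arises in
this way.

\subsection{Singular vectors}

For $\alpha\in\Phi$ and $m,n\geq1$ define the \emph{wall}
\[
 H=H_{\alpha,m,n}=\{u\in\TT:\ u^\alpha q_1^mq_2^n=1\}.
\]
Its \emph{level} $|H|$ is $mn$ if $\alpha$ is long and $rmn$ if $\alpha$ is
short. For $u\in H$ put $u_H=u\,q_2^{n\alpha^\vee}$. A very general $u_H$
lies on no wall.

\begin{prop}\label{sing}
Let $\alpha$ be a simple root of $G$.

{\rm(i)} For generic $u$ we have $\cF_u\simeq\cF_{s_\alpha u}$.

{\rm(ii)} For $u\in H=H_{\alpha,m,n}$, the module $\cF_u$ has a submodule
or a quotient isomorphic to $\cF_{u_H}$, starting in degree $|H|$.
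\end{prop}

\begin{proof}
Let $\alpha=\alpha_l$. By Lemma \ref{miura} it suffices to treat the
component of $J\cup\{l\}$ containing $l$.

If $\alpha$ is short, we are dealing with the Fock module of the quantum
Virasoro algebra of highest weight $x+x^{-1}$, where $x^2=u^\alpha$. Its
Kac determinant \cite[Theorem 3.3]{BP} shows that for generic $x$ it is the
irreducible Verma module, which gives (i). If $x^2q_1^mq_2^n=1$, the
screening charges produce a nonzero singular vector at Virasoro level $mn$
\cite{SKAO,AKOS}. It is a rectangular Macdonald polynomial, and its weight
has parameter $xq_2^n$. By the Kac determinant it generates the irreducible
Fock module with that parameter, and the quotient is irreducible too.

The case of a long root is reduced to this one in Appendix A.
\end{proof}

\section{Kac determinant and Whittaker vector}

For a real coweight $\xi$ and a Laurent polynomial $f$, let $\deg_\xi f$ be
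the largest value of $\xi$ on the weights of $f$. This degree extends
additively to rational functions. It also makes sense on a wall for
$\alpha$ when $\xi\perp\alpha$. A nonzero Laurent polynomial satisfies
$\deg_\xi f+\deg_{-\xi}f\geq0$. We write $\xi^+$ for the dominant conjugate
of $\xi$, and
$\Res_Hf=\big((1-u^\alpha q_1^mq_2^n)f\big)\big|_H$.

\subsection{Kac determinant}

Fix an ordering of the modes. In degree $d$ there are $P(d)$ ordered kets
$|\mathbf a\rangle=T_{i_1,-n_1}\cdots T_{i_j,-n_j}|0\rangle$ with $n_a>0$,
and likewise $P(d)$ ordered bras $\langle\mathbf b|$. The weight of a word
is $\wt=\sum_a\bar\omega'_{i_a}$. Let $\mathsf A$ and $\mathsf B$ be the
matrices of the kets and bras in a fixed basis of $\cF_u$, and put
$K_d=\mathsf B\mathsf A=(\langle\mathbf b|\mathbf a\rangle)$.
By Proposition \ref{sing}(i), all vacuum matrix elements are $W$-invariant.

\begin{prop}\label{kac}
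Up to a nonzero constant,
\[
 \det K_d=\prod_{H=H_{\alpha,m,n},\ |H|\leq d}
 (1-u^\alpha q_1^mq_2^n)^{P(d-|H|)} .
\]
\end{prop}

\begin{proof}
By \eqref{lead}, the leading coefficient of $\det K_d$ is the Gram
determinant for the fields $T_i^\infty$. Divide their modes by
$(1-q_1)^{1/2}$ and let $q_1\to1$. By \eqref{rel} they become free bosons
with a nondegenerate commutator, so this coefficient is nonzero.

The letter $T_{i,-n}$ occurs $\sum_{m\geq1}P(d-mn)$ times in the kets. For
fixed $n$, the sum of $\bar\omega'_i$ over the available letters is
$\sum_l\omega_l$ if $r\mid n$, and $\sum_{l\ \rm long}\omega_l$ otherwise.
The same holds for the bras. So the leading weight is
\[
 2\sum_{l\ \rm long}\omega_l\sum_{m,n}P(d-mn)
 +2\sum_{l\ \rm short}\omega_l\sum_{m,n}P(d-rmn).
\]
This is also the leading weight of the product.

On a wall $H$ of a simple root, $\mathsf A$ or $\mathsf B$ has corank at
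least $P(d-|H|)$ by Proposition \ref{sing}(ii). By $W$-invariance the
product divides $\det K_d$. The quotient is $W$-invariant with leading
weight zero, hence constant.
\end{proof}

At a generic point of a wall the corank of $K_d$ equals the order of
vanishing of its determinant. So $K_d^{-1}$ has only simple poles. By
Cramer's rule and \eqref{lead},
\begin{equation}\label{cramer}
 \deg_\xi(K_d^{-1})_{\mathbf a\mathbf b}\leq
 -\pair{\wt\mathbf a+\wt\mathbf b}{\xi^+}.
\end{equation}

The matrices of the $T_{i,n}$ in the basis $|\mathbf a\rangle$ are
$W$-invariant rational functions. They are in fact polynomial, as we can
check at the generic point of a wall of a simple root. If $\cF_{u_H}$ is a
submodule there, then $\det\mathsf B$ accounts for the whole zero of
$\det K_d$, and $\mathsf A$ is invertible. If it is a quotient, the kets
span, over the local ring, the preimage of the kernel of
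$\cF_u\to\cF_{u_H}$, and this lattice is stable. The same holds for bras.

We obtain a polynomial family of \emph{Verma modules} $M_u=M_{wu}$
$(w\in W)$ with basis $|\mathbf a\rangle$. The maximal submodule is
$\bigoplus_d\ker K_d$. Off the walls, $M_u\simeq\cF_u$ is irreducible. At a
generic point of $H$ the two modules have the same composition factors, so
the maximal submodule of $M_u$ is $M_{u_H}$.

The vacuum eigenvalues of $T_{l,0}$, $l\notin J$, have leading terms
$u^{\omega_l}$. Hence they generate $\C[\TT]^W$ and separate $W$-orbits.

\subsection{Whittaker vector}

\begin{prop}\label{whit}
For $u$ on no wall there are a unique vector $\Psi=\sum_d\Psi_d$ and a
unique covector $\Psi^*=\sum_d\Psi^*_d$ of $\cF_u$, starting with the
vacua, such that for all $n>0$
\begin{equation}\label{W}
 T_{i,n}\Psi=\delta_{i,k}\delta_{n,1}\Psi,\qquad
 \Psi^*T_{i,-n}=\delta_{i,k^*}\delta_{n,1}\Psi^* .
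\end{equation}
\end{prop}

\begin{proof}
We treat $\Psi^*$; the other case is symmetric. The only candidate for
$\Psi^*_d$ is the coefficient of the ordered ket $T_{k^*,-1}^d|0\rangle$.
We must show that it vanishes on every other word $\mathbf w$ of degree $d$
in negative modes. Its value is a $W$-invariant polynomial, and by
\eqref{cramer} it has degree at most $\pair{\wt\mathbf w-d\varpi/2}{\xi}$
for dominant $\xi$. If this number is negative, the value is zero.

Take $\xi=(1,\dots,1)$ for $B_\ell$ and $C_\ell$, and the coroot of the
highest root for $F_4$ and $G_2$. Then
$\pair{\bar\omega'_i}{\xi}<n\pair{\varpi/2}{\xi}$ for every letter
$T_{i,-n}\neq T_{k^*,-1}$, with one exception. For $C_\ell$, the letters
$T_{\ell+1,-1}$, $T_{\ell+2,-1}$ and $T_{\ell,-2}$ all have
$\bar\omega'_i=n\varpi/2$.

For a word in these three letters the value is a constant, so it can be
computed with the fields $T_i^\infty$. On $M^{(2)}$ the coefficient of
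$w_{-1}^d$ vanishes on all other words of degree $d$ in negative modes,
because reordering never lengthens a word. Put this functional on the
factor $k^*$ and vacuum covectors on the other factors. The result
satisfies \eqref{W} for the $T_i^\infty$, so the constant is zero.
\end{proof}

Define the norm $\cZ_d(u)=\pair{\Psi^*_d}{\Psi_d}$. It is an entry of
$K_d^{-1}$. It is invariant under $W$, and for $C_\ell$ also under
$u\mapsto-u$, since $\omega'_k+\omega'_{k^*}$ lies in the root lattice. Its
poles are simple and lie on walls of level at most $d$. Moreover
\begin{equation}\label{Wrec}
 \deg_\xi\cZ_d\leq-d\pair{\varpi}{\xi^+},\qquad
 \Res_H\cZ_d=\cR_H(u)\,\cZ_{d-|H|}(u_H),
\end{equation}
where $\cR_H=\Res_H\cZ_{|H|}$. For the second formula, note that
$\Res_H\Psi$ lies in the maximal submodule $M_{u_H}$ and satisfies
\eqref{W}. The covector $\Psi^*$ is regular on $M_u$, and its restriction
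to $M_{u_H}$ satisfies \eqref{W} too. Now use uniqueness.

\subsection{Poles of the residues}

For $H=H_{\alpha,m,n}$ write $c_\beta=\pair{\beta}{\alpha^\vee}$, and define
\begin{equation}\label{RH}
 R_H(u)=\sideset{}{'}\prod_{\beta\in\Phi,\ c_\beta>0}\
 \prod_{a=1}^{c_\beta m}\prod_{b=1}^{c_\beta n}
 \frac1{1-u^\beta q_1^aq_2^b}\qquad(u\in H),
\end{equation}
omitting the factor $(\beta,a,b)=(\alpha,m,n)$. Let $e_H(u)$ be the number
of factors of $1/R_H$ that vanish at $u$, and let $\sigma(u)$ be the number
of walls through $u$. Then
\begin{equation}\label{count}
 \sigma(u)-\sigma(u_H)=1+e_H(u).
\end{equation}
Indeed, let $c=c_\beta>0$ and $u^\beta=q_1^{-a}q_2^{-b}$ with $a,b\in\Z$.
The pair $\beta,s_\alpha\beta$ contributes
$([a>0]-[a>cm])([b>0]-[b>cn])$ to the left side, where $[\ ]$ is $1$ or $0$
according to the truth of the inequality.

Let $L$ be a component of $H\cap H'$, where $H'$ is another wall, and let
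$u\in L$ be very general. The roots with $u^\beta\in q_1^\Z q_2^\Z$ form a
system $\Phi_L$ of rank two, on which
$u^\beta=q_1^{-\mu(\beta)}q_2^{-\nu(\beta)}$ for linear forms $\mu,\nu$.
The walls containing $L$ correspond to the roots of $\Phi_L$ in the open
cone $\Gamma=\{\mu>0,\ \nu>0\}$. Thus $e_H>0$ on $L$ if and only if
\begin{equation}\label{cone}
 \delta\in\Gamma\ \text{ and }\ c_\delta\alpha-\delta\in\overline\Gamma
 \quad\text{for some }\delta\in\Phi_L\setminus\{\alpha\}.
\end{equation}
The level of $\beta$ is proportional to
$\mu(\beta)\nu(\beta)/(\beta,\beta)$. So \emph{at most two walls of a given
level contain $L$}.

\begin{lemma}\label{link}
If $\cR_H$ has a pole along $L$, then $e_H>0$ on $L$.
\end{lemma}

\begin{proof}
The words of total degree zero act on the vacuum of $M_{u_1}$ by a
character. Say that $u_1$ \emph{occurs} in $M_u[d]$ if this character is a
composition factor of the degree $d$ part of $M_u$. Over the completed
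local ring at $u$, these words generate a finite algebra acting on $M[d]$.
By lifting idempotents, choose an idempotent $\pi$ in it that is $1$ on
this character and $0$ on all other simple modules.

Let $H'\ni u$ have level at most $d$. The residue of $K_d^{-1}$ on $H'$
takes values in $\ker K_d$, which is generically $M_{u_{H'}}[d-|H'|]$. The
rank of $\pi$ there is its trace, that is, the multiplicity of $u_1$ in
$M_{u_{H'}}[d-|H'|]$. Hence $\pi K_d^{-1}$ has no pole on $H'$ near $u$
unless $u_1$ occurs in that space.

We first show that if $u_1$ occurs in $M_u[d]$ with $d>0$, then
$\sigma(u_1)<\sigma(u)$. It does not occur in the irreducible quotient.
Indeed, the degree $d$ part of that quotient is zero or simple. If it is
nonzero, some word factoring through the vacuum acts nontrivially on it,
whereas such words vanish in our character. So
$\pi=(\pi K_d^{-1})K_d$ is nonzero on $\ker K_d(u)$, and $\pi K_d^{-1}$ has
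a pole. Therefore $u_1$ occurs in some $M_{u_{H'}}[d-|H'|]$. By induction
and \eqref{count}, $\sigma(u_1)\leq\sigma(u_{H'})<\sigma(u)$.

Now take $d=|H|$, $u\in L$ very general and $u_1=u_H$. On $H$, the
idempotent $\pi$ is $1$ on the line $\ker K_d$, so
$\Res_HK_d^{-1}=\Res_H\pi K_d^{-1}$. Since $\cR_H$ has a pole, $u_H$ occurs
in $M_{u_{H'}}[d-|H'|]$ for some $H'=H_{\beta,a,b}\neq H$ through $u$.
If $|H'|<d$, then $\sigma(u_H)<\sigma(u_{H'})<\sigma(u)$, and \eqref{count}
gives $e_H(u)>0$.

If $|H'|=d$, then $u_H=w\,u_{H'}$ on all of $L$, for some $w\in W$. This
$w$ fixes the directions of $L$, so it lies in a parabolic subgroup of rank
two. It fixes $\mu$ and is not the identity, so it is a reflection
$s_\gamma$ with $\mu(\gamma)=0$. Also $s_\gamma(u)u^{-1}$ is $q_2$ raised
to an element of the coroot lattice. As $G$ is simply connected, this
forces $\gamma\in\Phi_L$. Comparing powers of $q_2$, we see that the
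reflection $s_\alpha s_\gamma s_\beta$ fixes $\nu$. So both boundary rays
of $\Gamma$ contain roots of $\Phi_L$.

Consequently the two angular neighbours of $\alpha$ in $\Phi_L$ lie in
$\overline\Gamma$. One of them, say $\delta$, lies in $\Gamma$, because
$\beta$ does. The other is $c_\delta\alpha-\delta$. This is \eqref{cone}.
\end{proof}

\section{Instanton partition functions}

Let $\Bun_d$ be the moduli space of $G$-bundles on $\PP^2$ with instanton
number $d$, framed along the line at infinity $l_\infty$. The torus
$\TT\times(\C^*)^2$ acts on it, and the coordinates of $\C^2$ have
characters $q_1,q_2$. The $d$-instanton partition function is the character
\[
 Z_d(u)=\operatorname{ch}\C[\Bun_d].
\]
It is a $W$-invariant rational function on the adjoint torus, and $Z_0=1$.
The following is proved in Appendix B.

\begin{prop}\label{geom}
As a function of $u$, $Z_d$ has at most simple poles on the walls of level
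at most $d$, and no other poles. We have
\[
 \Res_HZ_d=R_H(u)\,Z_{d-|H|}(u_H),
\]
and $\deg_\xi Z_d<0$ for $d>0$ and $\xi\neq0$.
\end{prop}

\begin{theorem}
Let $G$ be of type $B_\ell$, $C_\ell$, $F_4$ or $G_2$. Let $\Psi$ and
$\Psi^*$ be the Whittaker vector and covector \eqref{W} in the twisted
module $\cF_u$ of the quantum $\cW$ algebra of $G'$. There is a constant
$\gamma\neq0$, depending only on $G$, $q_1$ and $q_2$, such that
\[
 \pair{\Psi^*_d}{\Psi_d}=\gamma^d\operatorname{ch}\C[\Bun_d]
 \qquad\text{for all }d\geq0 .
\]
\end{theorem}

The constant $\gamma$ only rescales the instanton counting parameter.

\begin{proof}
For $H=H_{\alpha,m,n}$ and $\xi\perp\alpha$, the symmetry
$\beta\mapsto c_\beta\alpha-\beta$ in \eqref{RH} gives
\[
 \deg_\xi R_H=-mn\,N(\xi),\qquad
 N(\xi)=\tfrac12\sum_{c_\beta>0}c_\beta^2\,|\pair{\beta}{\xi}| .
\]
If $\alpha$ is long, then $\alpha^\perp$ is spanned by vectors with
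$N(\xi)=\pair{\varpi}{\xi^+}$:
\[
\begin{array}{c|c|c|c}
G&\alpha&\xi&N(\xi)=\pair{\varpi}{\xi^+}\\ \hline
B_\ell&e_1-e_2&e_i\ (i\geq3);\quad(1,\dots,1)&2;\quad2\ell-3\\
C_\ell&2e_\ell&e_i\ (i<\ell)&1\\
F_4&\text{any}&\text{coroots of long roots}\perp\alpha&5\\
G_2&\text{any}&\text{coroot of a short root}\perp\alpha&4
\end{array}
\]
The same equality holds for $-\xi$. By \eqref{Wrec}, $\cR_H/R_H$ has degree
at most $0$ in all these directions.

\smallskip
\emph{Step 1: $d=1$.} The walls of level one are the $H_{\alpha,1,1}$ with
$\alpha$ long. On them $\cR_H$ has at most simple poles, and by Lemma
\ref{link} only where $R_H$ has a pole. So $\cR_H/R_H$ is a Laurent
polynomial, and by the degree bounds it is constant on each component of
$H$. The group generated by $W$ and the centre permutes these components
transitively, so we get a single constant $\gamma$. Then
$\cZ_1-\gamma Z_1$ is a Laurent polynomial of negative degree in opposite
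directions, hence zero.

If $k=k^*$, then $\cZ_1\neq0$, because the leading Gram matrix in degree
one is diagonal. Otherwise $K_1$ has size two. If $\cZ_1$ vanished,
$\det K_1$ would be a product of two nonconstant entries, each
$W$-invariant and homogeneous under the centre. This contradicts
Proposition \ref{kac} and the transitivity just mentioned. So
$\gamma\neq0$.

\smallskip
Now let $d\geq2$, assume the theorem in lower degrees, and put
$D=\cZ_d-\gamma^dZ_d$. For $|H|<d$ we have $\cR_H=\gamma^{|H|}R_H$. So by
\eqref{Wrec} and Proposition \ref{geom}, $D$ has poles only on walls of
level $d$. For such a wall put $\rho=\Res_HD=\cR_H-\gamma^dR_H$. Then:
\begin{itemize}
\item[$(*)$] The poles of $\rho$ are simple. Each of them lies on a second
wall of level $d$ on which $D$ has a pole, and satisfies $e_H>0$.
\end{itemize}
It suffices to prove $\rho=0$ for all $H$, for then $D$ vanishes as in
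Step 1. We exclude the case $G=C_\ell$, $d=2$ until Step 4.

\smallskip
\emph{Step 2: long roots.} By $(*)$ and the degree bounds, $\rho/R_H$ is
constant on each component of $H$. We exhibit a pole of $R_H$ that $\rho$
cannot have. Choose $\beta$ with $c_\beta=1$, long if $G\neq C_\ell$, and
consider the locus $u^\beta p=1$ in $H$.

If $m,n\geq2$, then $R_H$ has a double pole there, coming from $\beta$ and
$\alpha-\beta$. If $m=1$ or $n=1$, the only other wall through this locus
is $H_{\beta,1,1}$. Its level is $1$ if $G\neq C_\ell$ and $2$ if
$G=C_\ell$, hence less than $d$. In both cases $(*)$ gives $\rho=0$.

\smallskip
\emph{Step 3: short roots.} Here $d=rmn$, and only short walls remain in
$(*)$. For $\xi\perp\alpha$,
\[
 \deg_{\pm\xi}\rho\leq-mn\,\min\{r\pair{\varpi}{\xi^+},\,N(\xi)\}.
\]
It is enough to find one $\xi$ for which the denominator of $\rho$ has
smaller degree than $mn$ times this minimum.

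For $B_\ell$, $F_4$ and $G_2$ we count all short walls of level $d$. There
are at most $mn$ for each root, so the denominator has degree at most
$mn\,S$, where $S=\frac12\sum_{\beta\ \rm short}|\pair{\beta}{\xi}|$. Take
$\alpha=e_\ell$ and $\xi=e_1$ for $B_\ell$. For $F_4$ and $G_2$ take the
coroot of a long root orthogonal to $\alpha$. The triples
$(S,\ r\pair{\varpi}{\xi^+},\ N(\xi))$ are $(1,4,4)$, $(6,10,10)$ and
$(2,8,10)$. So $\rho=0$.

For $C_\ell$ take $\alpha=e_1-e_2$ and $\xi=(1,\dots,1)$. Then
$r\pair{\varpi}{\xi}=2\ell$ and $N(\xi)=2\ell+4$. Let the second wall be
$H_{\beta,a,b}$, with $\beta$ short and $ab=mn$. Inspect \eqref{cone} in
the systems $A_1\times A_1$, $A_2$ and $B_2$. It forces $\beta$ to be one
of $e_1\pm e_i$, $-e_2\pm e_i$ $(i\geq3)$, $\pm(e_1+e_2)$, and it forces
$\alpha-\beta\in\overline\Gamma$. Hence $(a,b)=(m,n)$. The denominator has
degree at most $2\ell-2$, and $\rho=0$.

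\smallskip
\emph{Step 4: $G=C_\ell$ and $d=2$.} We begin with the short wall
$H=H_{\alpha,1,1}$, keeping $\alpha$ and $\xi$ as above. Now \eqref{cone}
also allows the four long walls with root $2e_1$ or $-2e_2$ and indices
$(1,2)$ or $(2,1)$. The denominator of $\rho$ has degree at most $2\ell+2$.
Since $\deg_\xi R_H=-2\ell-4$, it suffices to prove
\begin{equation}\label{extra}
 \deg_\xi\cR_H\leq-2\ell-4 .
\end{equation}
The bound for $-\xi$ then follows by applying $-s_\alpha$.

Replace $u$ by $us^\xi$, and divide each bra and ket by its factor
$(us^\xi)^{\wt}$. The Gram matrix becomes a polynomial $\widetilde K$ in
$s^{-1}$, whose powers count the factors $A_\ell^{-1}$. By Proposition
\ref{kac}, $\Res_H\widetilde K^{-1}$ has rank one and a finite nonzero
limit as $s\to\infty$.

In this limit the $\ell$ kets $T_{i,-2}|0\rangle$, $i\leq\ell$, lie in
$F^\perp$, and the last of them is $y_{\ell,-1}|0\rangle$. Modulo that
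vector, the three remaining kets form a basis of the degree two part of
$M^{(2)}\otimes M^{(2)}$. The same holds for bras. So the null vectors of
the limit matrix involve only the first $\ell$ kets and bras.

Each $A_\ell^{-1}$ brings one more current on the first factor $M^{(2)}$.
Hence an entry of $\widetilde K$ is even or odd in $s$ according to the
number of letters $T_{\ell+1}$ in it. So the entries of the residue that
join $T_{k,1}^2$ or $T_{k^*,-1}^2$ to one of the first $\ell$ vectors are
$O(s^{-2})$. As the rank is one, the entry joining the two squares is
$O(s^{-4})$. Restoring the factor $s^{-2\ell}$ gives \eqref{extra}.

Thus $D$ has no pole on the short walls. The argument of Step 2 now applies
to the long walls, since $H_{\beta,1,1}$ is short.
\end{proof}

For example, let $G=G_2$ and $d=1$. Then $\Bun_1$ is the product of $\C^2$
and the minimal nilpotent orbit, and
\[
 Z_1=\frac{(1+p)(1+p\chi_7(u)+p^2)}
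 {(1-q_1)(1-q_2)\prod_{\alpha\ \rm long}(1-pu^\alpha)},\qquad
 \cZ_1=-\frac{\langle0|T_{6,1}T_{1,-1}|0\rangle}{\det K_1},
\]
where $\chi_7$ is the seven-dimensional character. The product over long
roots is the Kac determinant. By the theorem, the numerator is a two-point
function of the currents of the two $27$-dimensional representations of
$E_6$.

\section{Conclusion and discussion}

Every non-simply-laced simple group arises from a centrally twisted sector
of a quantum $\cW$ algebra of type $D$ or $E$. Its five-dimensional
instanton partition function is a single entry of the inverse Gram matrix
of that sector.

We have assumed generic $q$ and $t$, and we have not evaluated $\gamma$ in
closed form. Our result is an identity of partition functions. An action of
the algebra on a $K$-theory of the moduli spaces, analogous to the action
in \cite{BFN}, remains to be found. For $C_\ell$ we expect that the other
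choice of $k^*\in\{\ell+1,\ell+2\}$ gives the theory with nontrivial
discrete theta angle, but we have not proved this.

\section*{Appendix A: Singular vectors for long roots}

We prove Proposition \ref{sing} for $G'=SL_{2r}$, with $J$ the complement
of the middle node. Put $x=u^{\omega'_r}$, so that $u^\alpha=x^2$.

Let $\cE$ be the quantum toroidal algebra of $\mathfrak{gl}_1$, with
currents $e(z),f(z),\psi^\pm(z)$ and the Drinfeld coproduct. It is graded
by $\Z^2$: the mode $e_n$ has degree $(1,n)$, and the modes of $\psi^\pm$
have degrees $(0,n)$. It has central elements $\kappa_{\mathbf x}$,
multiplicative in $\mathbf x\in\Z^2$. We use three known facts.
\begin{itemize}
\item[(a)] A tensor product of $N$ Fock representations of $\cE$ is
$F\otimes F^\psi$, where $F$ is the Fock space for $SL_N$ and $F^\psi$ is
the Fock space of the modes of $\psi^\pm$. The currents $e(z)$ and $f(z)$
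are $T_1$ and $T_{N-1}$ times vertex operators on $F^\psi$
\cite{FHSSY}.
\item[(b)] A central extension of $SL_2(\Z)$ acts on $\cE$, compatibly with
the grading and the $\kappa_{\mathbf x}$ \cite{Mi,BS,Sc}. Let $\mathbf x$
be primitive with positive first coordinate, and let $P_{j\mathbf x}$ be
the image in degree $j\mathbf x$ of a mode of $\log\psi^+$. Up to powers of
$\kappa_{\mathbf x}$, the coproduct of $P_{j\mathbf x}$ is
$P_{j\mathbf x}\otimes1+1\otimes P_{j\mathbf x}$ plus terms whose factors
have degrees not proportional to $\mathbf x$ \cite{BS,Ne1}.
\item[(c)] If $\kappa_{(0,1)}=1$, an irreducible highest weight module with
finite-dimensional graded pieces is determined by the eigenvalue of
$\psi^+(z)$ on its top. This is a rational function, and its degree is the
dimension of the piece of degree one \cite{Mi}.
\end{itemize}
In (a), each factor may be twisted by $e(z)\mapsto cz^we(z)$, with the
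corresponding change of $f$ and $\psi^\pm$. This produces the zero modes
and the winding, up to powers of $p$.

Take $r$ factors with $w=(0,\dots,0,-1)$ and pass to $\varepsilon=0$. We
obtain an $\cE$-module $\mathsf V_r(c)=M^{(r)}\otimes F^\psi$, on which
$e(z)$ is $cz^{-1/r}T_1(z)$ times a vertex operator. It has character
$\prod_{n\geq1}(1-\mathsf x^n)^{-1}$. We allow $r=1$, where it is a Fock
representation. An element of degree $(i,n)$ lowers the degree by $rn-i$.
The element $\kappa_{(i,n)}$ acts as $\kappa^{rn-i}$, where $\kappa$ is the
level of one Fock representation. By (a) with $N=2r$,
\begin{equation}\label{VV}
 \cF_u\otimes F^\psi\simeq\mathsf V_r(c_1)\otimes\mathsf V_r(c_2),\qquad
 (c_1^r,c_2^r)=(p^gx,\ p^{-g}x^{-1}),
\end{equation}
for a rational number $g$, after an overall rescaling of $e(z)$. All the
$T_i$ are obtained from $T_1$ by the quadratic relations of \cite{AKOS}.
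So $\cE$-submodules of \eqref{VV} correspond to submodules of $\cF_u$, and
likewise for homomorphisms.

Pull back by an automorphism in (b) taking $(0,1)$ to $(r,1)$. The
resulting grading and central character are the same for every $r$. By (c),
the top of $\mathsf V_r(c)$ has eigenvalue $\varphi(z/a)$, where $\varphi$
is a rational function of degree one that does not depend on $r$. The
rescaling $e\mapsto ce$ shows that $a$ is a constant times $c^r$.

In the coproduct in (b), the additional terms kill the top of a tensor
product. So the top of \eqref{VV} has eigenvalue
$\varphi(z/a_1)\varphi(z/a_2)$, with $a_i$ proportional to $c_i^r$. Thus
the pulled-back module has the same highest weight and the same character
as the one for $r=1$ with parameters $c_1^r,c_2^r$. The latter is the
quantum Virasoro Fock module tensored with $F^\psi$, and it is generically
irreducible. So the two families are generically isomorphic. The traces of
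degree zero elements then agree identically, and the two modules have the
same composition factors for all parameters.

In particular, exchanging $c_1^r$ and $c_2^r$ preserves the generic
isomorphism class. This exchange sends $x$ to $p^{-2g}x^{-1}$. The vacuum
eigenvalue of $T_{r,0}$ is $x+x^{-1}$, because the currents on $M^{(r)}$
have no zero modes. Hence $g=0$, and (i) follows.

If $x^2q_1^mq_2^n=1$, the Virasoro case shows that $\cF_u$ has length two.
Its second composition factor is the irreducible module with parameter
$xq_2^n$, starting in degree $mn$. This is $\cF_{u_H}$, which proves (ii).

\section*{Appendix B: Residues of the instanton partition function}

We prove Proposition \ref{geom}. We identify a $G$-bundle with its adjoint
bundle $E$ of Lie algebras, and use the adjoint torus. Framed vector
bundles satisfy $H^0(E(-l_\infty))=H^2(E(-l_\infty))=0$. So a morphism
between them, in particular a bracket, is determined by its restriction to
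$l_\infty$.

The variety $\Bun_d$ is smooth and irreducible of dimension $2h^\vee d$.
It has a $G$-invariant symplectic form and tangent spaces
$\Tan_E=H^1(E(-l_\infty))$. Let $X_d$ be the normalization of its Uhlenbeck
space \cite{BFG}. It is affine and maps finitely to the ADHM Uhlenbeck
space $\mathcal U$ of rank $\dim\g$. The image consists of the pairs
$(E,2h^\vee Z)$ with $E\in\Bun_{d-j}$ and $Z\in S^j\C^2$; we call such a
point $(E,Z)$. The complement of $\Bun_d$ has codimension
$2h^\vee-2\geq4$, so $\C[\Bun_d]=\C[X_d]$. Dilations contract $X_d$ to a
point $o$.

\subsection*{B.1 Behaviour at infinity}

By \cite{Fl} the symplectic form extends to an equivariant resolution of
$X_d$. Its top power shows that $X_d$ has canonical, hence rational,
singularities. So $Z_d$ is the Euler characteristic of $\mathcal O$ on the
resolution, which we compute by localization.

For $d>0$ the $G$-module $\C[X_d]$ is nontrivial, so it has weights on
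which $\xi$ is positive. It embeds in the completed local ring at each
fixed point. Hence every fixed component has a conormal weight on which
$\xi$ is positive, and its contribution has negative degree.

\subsection*{B.2 Local structure}

\begin{lemma}\label{local}
Let a subtorus $S$ fix $E\in\Bun_e$, and let $E$ be $S$-equivariantly
trivialized on $\C^2$. Exactly one point of $X_{e+j}$ lies over
$(E,j\cdot0)$. Its formal neighbourhood is $S$-equivariantly isomorphic to
that of $(o,0)$ in $X_j\times\Tan_E$. Here $S$ acts on $X_j$ through its
action on the plane and on the fibre $E_0$.
\end{lemma}

\begin{proof}
\emph{Deformations on the punctured plane.} Let
$P^\circ=\PP^2\setminus\{0\}$, which is covered by two affine charts. For a
complete local ring $(A,\mathfrak m)$ let $\cD_E(A)$ be the set of formal
deformations of the framed bundle $E|_{P^\circ}$. They have no
automorphisms. Choose an $S$-stable complement $\mathsf H$ to the
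coboundaries among the \v Cech cochains of $E(-l_\infty)$. The exponential
identifies $\mathsf H\widehat\otimes\mathfrak m$ with $\cD_E(A)$.

Restrict a cocycle to $\C^2\setminus\{0\}$ and factor it uniquely as
$g_1\exp(\zeta)g_2$ according to
\[
 \g[x^{\pm1},y^{\pm1}]=\g[x^{\pm1},y]\oplus
 x^{-1}y^{-1}\g[x^{-1},y^{-1}]\oplus y^{-1}\g[x,y^{-1}].
\]
The linear part of the map to $\zeta$ is the restriction map on $H^1$. By
Mayer--Vietoris it is onto, with kernel $\Tan_E$. Choose an equivariant
projection $\mathsf H\to\Tan_E$, and do the same for the trivial bundle
$O$. We obtain a natural $S$-equivariant bijection
\begin{equation}\label{DD}
 \cD_E(A)\simeq\cD_O(A)\times(\Tan_E\otimes\mathfrak m).
\end{equation}
Corresponding deformations are isomorphic over $\C^2\setminus\{0\}$.

\emph{Families.} Now let $A$ be a complete normal local domain with residue
field $\C$. A \emph{family of type $(E,j)$} is a framed coherent sheaf with
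a bracket on $\PP^2_A$, subject to three conditions. It is a $\g$-bundle
outside a closed set that meets the closed fibre at most in the origin. It
restricts to $E$ on the rest of the closed fibre. Its generic fibre is a
point of $\Bun_{e+j}$. Let $\cD_E^j(A)\subset\cD_E(A)$ consist of the
deformations that come from such families.

We claim that $\cD_E^j(A)$ is in bijection with the maps
$\operatorname{Spec}A\to X_{e+j}$ that send the generic point into
$\Bun_{e+j}$ and the closed point to a point over $(E,j\cdot0)$.

A family gives a rational map to $\mathcal U$. Over a discrete valuation
ring, the reflexive hull of the family is a flat family of torsion-free
sheaves, so the map is regular there. By normality we get a morphism to
$X_{e+j}$. The image of the closed point can be computed on a general arc.
It is $(E,j\cdot0)$, where $2h^\vee j$ is the colength of the special
torsion-free sheaf in its double dual. In particular, \emph{$j$ is
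determined by the completed stalk of the family at the origin}. The map
depends only on the element of $\cD_E(A)$. Indeed, that element determines
the generic fibre on every infinitesimal neighbourhood of $l_\infty$, and
hence on $\PP^2$.

Conversely, away from the universal cycle the cohomology of the ADHM monad
is a vector bundle. It descends to $\mathcal U\times\PP^2$, because the
stabilizers of closed orbits act trivially on its fibres. Pull it back to
$X_{e+j}\times\PP^2$ and extend it reflexively. The bracket extends by
normality, and we get a universal family, which can be pulled back to $A$.

To see that the constructions are inverse, consider two families with
isomorphic generic fibres. The isomorphism has no pole along a prime of
height one. Otherwise its leading term would be a nonzero morphism of
framed bundles vanishing on $l_\infty$. So it extends to the locus where
both families are bundles. This proves the claim.

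\emph{Gluing.} Take a family of type $(E,j)$ and the corresponding element
of $\cD_O(A)$ in \eqref{DD}. Modulo each $\mathfrak m^n$, glue the family on
$\C^2$ to this deformation on $P^\circ$. Grothendieck's existence theorem
gives a coherent sheaf with bracket on $\PP^2_A$, with the same completed
stalk at the origin. Every point where it is not a $\g$-bundle specializes
to the origin, and so is detected by that stalk. Hence it is a family of
type $(O,j)$. The construction also works in the other direction, and
\eqref{DD} restricts to
\[
 \cD^j_E(A)\simeq\cD^j_O(A)\times(\Tan_E\otimes\mathfrak m).
\]
This is natural for local homomorphisms under which the generic fibre
remains a bundle. Apply it to the completed local rings of
$X_j\times\Tan_E$ at $(o,0)$, and of $X_{e+j}$ at any point over
$(E,j\cdot0)$. We obtain mutually inverse equivariant maps.
\end{proof}

\subsection*{B.3 Fixed bundles and residues}

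A pole of $Z_d$ in $u$ lies on a divisor $\{\chi=\zeta\}$, where
$\chi=u^\lambda q_1^aq_2^b$ is a primitive character with $\lambda\neq0$,
and $\zeta$ is a root of unity of some order $h$. Put $S=\ker\chi^h$. Embed
$X_d$ equivariantly in a representation, and let $\mathsf N$ be the span of
the coordinates that are not $S$-invariant. Then
\begin{equation}\label{kos}
 Z_d=\lambda(\mathsf N)^{-1}\sum_i(-1)^i
 \operatorname{ch}H_i\big(\mathsf N;\C[X_d]\big),
\end{equation}
and the Koszul homology is supported on $X_d^S$. So there is no pole unless
$S$ fixes a point other than $o$. Since $S$ maps onto $(\C^*)^2$, such a
point lies over $(E,j\cdot0)$ with $E$ nontrivial.

The intersection of $S$ with the adjoint torus is $\ker(h\lambda)$. It acts
on $E$ by automorphisms, so $E$ reduces to its connected centralizer. Framed
torus bundles are trivial, so some root $\alpha$ is a multiple of
$h\lambda$. Roots are primitive in the root lattice. Hence $h=1$ and
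$\alpha=\pm\lambda$, and $E$ comes from an indecomposable toric bundle of
rank two through the root $SL_2$.

By \cite{Ka}, such a bundle is, up to twist, the cokernel of
\[
 (X^m,Y^n,Z^c):\ \mathcal O\longrightarrow
 \mathcal O(m)\oplus\mathcal O(n)\oplus\mathcal O(c),\qquad m,n,c\geq1 .
\]
Triviality on $l_\infty=\{Z=0\}$ means $c=m+n$. The bundle is then an
extension of the ideal $(x^m,y^n)$ by $\mathcal O$, and $c_2=mn$. For the
appropriate sign of $\alpha$, its weights at infinity are $u^{\pm\alpha/2}$
with $u^\alpha q_1^mq_2^n=1$. Its weights at the origin are
$(u^{\alpha/2}q_2^n)^{\pm1}$.

Thus the divisor is a wall $H=H_{\alpha,m,n}$, the instanton number of $E$
is $|H|$, and $S$ acts on $E_0$ through $u_H$. A homogeneous basis of the
fibre at the origin lifts to an equivariant trivialization on $\C^2$.
Localization gives
\[
 \Tan_E=\sum_{\beta\in\Phi}\frac{u^\beta-u_H^\beta}{(1-q_1)(1-q_2)},\qquad
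 \Tan_E^*=p\Tan_E=\sum_{c_\beta>0}\sum_{a=1}^{c_\beta m}
 \sum_{b=1}^{c_\beta n}u^\beta q_1^aq_2^b ,
\]
where the last equality comes from pairing $\beta$ with $s_\alpha\beta$.

The equivariant framings form a single orbit, with coordinate
$\chi=u^\alpha q_1^mq_2^n$. By Lemma \ref{local}, $X_d^S$ is the union of
$o$ and one such orbit when $d\geq|H|$. The character of a finitely
generated equivariant module supported on this curve has at most a simple
pole at $\chi=1$. Its residue is the sum of the $S$-characters weighted by
their generic lengths. So the residue of \eqref{kos} depends only on the
completed local ring at a point of the orbit. It does not depend on
$\mathsf N$, because adding a generator multiplies the Koszul character and
$\lambda(\mathsf N)$ by the same factor. We may therefore compute it on
$X_{d-|H|}\times\Tan_E$. The first factor gives $Z_{d-|H|}(u_H)$. The
second, with the direction of the orbit removed, gives $R_H(u)$. This
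completes the proof of Proposition \ref{geom}.

\end{document}
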